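\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{theorem}{Theorem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title{\bf The Giant Component of a Hamming Graph with Random Incompatibilities, and the Clustering Threshold of Random $k$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Regard the vertices of the Hamming graph on $\Z_q^n$ as genotypes. Choose $\alpha n$ random combinations of $k$ alleles, and remove every genotype that carries one of them. The result is a random site subgraph with strong correlations, and for $q=2$ it is the solution graph of random $k$-SAT. Let $\lambda=\alpha k/q^k$, with $q$ fixed and $k$ large. We prove that for $\lambda\le\log k-26\log\log k$, all but an exponentially small fraction of the remaining vertices belong to one component and are joined by paths of length $O(n)$ (a.a.s.\ as $n\to\infty$). For $\log k+2\log\log k\le\lambda\le k/16$, every component contains an exponentially small fraction of them. Thus the solutions of random $k$-SAT form a giant component under single flips up to density $(1+o_k(1))2^k\log k/k$, the density at which they are known to shatter. This confirms, to leading order in $k$, a prediction of statistical physics. We also show that below the threshold every locus of a typical remaining genotype can be given any allele by a path of length $o(n)$.
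\end{abstract}

\section{Introduction}

The study of giant components began with the work of Erd\H{o}s and R\'enyi on the complete graph~\cite{ER}. On the hypercube, the threshold for a giant component was found by Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} when edges are removed independently, and by Bollob\'as, Kohayakawa and \L uczak~\cite{BKL} when vertices are. Sivakoff~\cite{Siv} found the threshold for random site subgraphs of the Hamming torus and showed that it differs from the one for edge subgraphs. Independent site percolation has since been analyzed on wide classes of regular graphs~\cite{DK,DKM}. As usual, a statement holds asymptotically almost surely (a.a.s.) if its probability tends to $1$ as $n\to\infty$.

The motivation given in~\cite{Siv} comes from the theory of fitness landscapes~\cite{Gav}. Vertices are genotypes, edges are single mutations, and the retained vertices are the viable genotypes. The question is whether a population can get from one viable genotype to another without passing through an inviable one. The results above assume that different genotypes are viable independently. The standard genetic explanation of inviability is different: certain combinations of alleles are incompatible, and one such combination kills every genotype that carries it. Gravner, Pitman and Gavrilets~\cite{GPG} studied percolation with random incompatibilities, and analyzed those between two loci. We locate the threshold for a giant component when each incompatibility involves many loci.

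The model is as follows. There are $n$ {\em loci}, and an {\em allele} is a pair $(x,a)$ with $x\in[n]$ and $a\in\Z_q$. A {\em genotype} $\sigma\in\Z_q^n$ is identified with its set of alleles $\{(x,\sigma_x):x\in[n]\}$. Two genotypes are adjacent if their Hamming distance $d(\sigma,\tau)$ is one. We choose $m=\lfloor\alpha n\rfloor$ {\em incompatibilities} independently and uniformly among the sets of $k$ alleles at distinct loci. A genotype is {\em viable} if it contains none of them. Let $G$ be the subgraph induced by the viable genotypes, and let $Z$ be its number of vertices.

For $q=2$ the viable genotypes are the satisfying assignments of a random $k$-SAT formula. Physicists have long predicted that nearly all of these form one connected cluster at low density, and that this cluster breaks into exponentially many pieces well before the formula becomes unsatisfiable~\cite{MPZ}. The predicted density for the break-up is asymptotic to $2^k\log k/k$~\cite{KMRSZ}. Achlioptas and Coja-Oghlan~\cite{ACO} proved that the solutions do shatter above this density. The other half of the prediction, that there is a giant component below it, is the subject of this paper.

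The relevant parameter is
\begin{equation*}
\lambda=\alpha k/q^k .
\end{equation*}
A given mutation of a given genotype creates a number of new incompatibilities that is approximately Poisson with mean $\lambda$. An incompatibility carried by a genotype can be removed by a mutation at any of its $k$ loci, and the number of such mutations that create no new incompatibility is of order $ke^{-\lambda}$. This suggests a transition near $\lambda=\log k$.

\begin{thm}\label{thm-sub}
Fix $q\ge2$, let $k$ be sufficiently large, and suppose that $\log k+2\log\log k\le\lambda\le k/16$. Then a.a.s.\ $G$ is nonempty and each of its components has at most $e^{-n/(k\log k)}Z$ vertices.
\end{thm}

\begin{thm}\label{thm-giant}
Fix $q\ge2$, let $k$ be sufficiently large, and suppose that $0<\lambda\le\log k-26\log\log k$. Then a.a.s.\ there is a set of at least $(1-e^{-n/k})Z$ viable genotypes, any two of which are joined by a path in $G$ of length at most $Cn$, where $C=C(k)$.
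\end{thm}

\noindent So the giant component disappears at
\begin{equation*}
\alpha=\frac{q^k}{k}\bigl(\log k+O(\log\log k)\bigr).
\end{equation*}
Theorem~\ref{thm-giant} is the main result. For $q=2$, Theorem~\ref{thm-sub} is essentially the shattering theorem of~\cite{ACO}, and we include a short proof that covers every $q$. We make no claim about small $k$, or about the mixing time of random walk on the giant component.

The strongest earlier results we know on a giant component for random $k$-SAT are those of Chen, Mani and Moitra~\cite{CMM} and Chen et al.~\cite{CGGGHMM}. They require $\alpha\le 2^{ck}$ for a constant $c<1$, and they allow $O(\log n)$ variables to change in one step. The sampling methods behind them have since been taken to $\alpha\le2^k/k^{O(1)}$~\cite{CLWYY}. For proper colorings of random graphs and hypergraphs with many colors, the connectivity threshold was found to first order by Anastos and Frieze~\cite{AF}. Coja-Oghlan's algorithm~\cite{CO} finds one solution of random $k$-SAT up to density $(1-o_k(1))2^k\log k/k$. From it we take the idea of repairing violated clauses by flips that do no harm, with a matching argument at the end.

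In Section~\ref{sec-sub} we bound $Z$ from below and prove Theorem~\ref{thm-sub}. The proof of Theorem~\ref{thm-giant} occupies Section~\ref{sec-super} and has four steps. In Section~\ref{sec-free} we show that harmless mutations are plentiful throughout a large ball around almost any genotype. In Section~\ref{sec-lower} we start from a straight path between two viable genotypes, which passes through inviable ones, and push it down with respect to a potential. Here it is essential that any three nearby genotypes can be improved by the {\em same} mutations. This step is modeled on the Morse lemma of Bestvina and Brady~\cite{BB}. In Section~\ref{sec-exact} we turn the lowered path into a path in $G$, by adapting the alternating tree argument of Haxell~\cite{Hax}. In Section~\ref{sec-size} we count the pairs to which the construction applies. Finally, in Section~\ref{sec-loose} we prove that every mutation can be compensated by a small number of others.

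\begin{thm}\label{thm-loose}
Under the hypotheses of Theorem~\ref{thm-giant}, a.a.s.\ at least $(1-e^{-n/k})Z$ viable genotypes $\sigma$ have the following property. For every allele $(x,a)$ there is a path in $G$ of length at most $n^{1-1/(5\log\log n)}$ from $\sigma$ to a genotype containing $(x,a)$.
\end{thm}

In the terminology of~\cite{ACO}, where the corresponding statement is proved for graph coloring, every variable of a typical solution is $o(n)$-loose.

Throughout, $k$ is large in terms of $q$, and $n$ is large in terms of $k$ and $\alpha$. Logarithms are natural, and we write
\begin{equation*}
\ell=\log k,\qquad u=n/k .
\end{equation*}
A Hamming ball of radius $r\le n$ contains at most $(eqn/r)^r$ genotypes.

\section{Subcritical behavior}\label{sec-sub}

Both main theorems need a lower bound on $Z$. We use the weighted second moment method of Achlioptas and Peres~\cite{AP}. Our weights cancel the second order terms as well as the first order ones, which gives a bound that holds a.a.s.

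\begin{prop}\label{prop-Z}
If $\lambda\le k/16$, then a.a.s.\ $Z\ge q^n\exp(-\lambda u-u/\ell)$.
\end{prop}

\begin{proof}
We may let the $k$ alleles $(x_i,a_i)$ of each incompatibility $c$ be independent and uniform. Indeed, the original model is recovered by conditioning on the event that no incompatibility repeats a locus, and its probability is bounded away from zero as $n\to\infty$. Put $\chi_i(\sigma)=q\mathbf 1\{\sigma_{x_i}=a_i\}-1$ and
\begin{equation*}
b=\sum_{j\ge3}\binom kj(q-1)^j,\qquad
w_c(\sigma)=1-\frac1b\sum_{I\subset[k],\,|I|\ge3}\ \prod_{i\in I}\chi_i(\sigma),\qquad
W=\sum_\sigma\prod_c w_c(\sigma).
\end{equation*}
Then $w_c(\sigma)=0$ when $c\subset\sigma$, and $\E W=q^n$. Since $b\ge q^k-k^2q^2$, we have both $m/b\le n/8$ and $m/b\le\lambda u+u/(2\ell)$.

If $\sigma$ and $\tau$ agree at $\omega n$ loci, then $\E\chi_i(\sigma)\chi_i(\tau)=q\omega-1$, and therefore
\begin{equation}\label{eq-pair}
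\E\, w_c(\sigma)w_c(\tau)=1+\frac1{b^2}\sum_{j\ge3}\binom kj(q\omega-1)^j .
\end{equation}
With $r=|q\omega-1|/(q-1)\le1$, the absolute value of \eqref{eq-pair} is at most $1+r^3/b$. Hence
\begin{equation*}
\E W^2\le q^{2n}\,\E e^{nr^3/8},
\end{equation*}
where now $\omega n$ is Binomial$(n,1/q)$. Hoeffding's inequality gives $\Pb(r\ge t)\le2e^{-nt^2/2}$. So $e^{nr^3/8}$ tends to $1$ in probability and has bounded second moment, and its mean tends to $1$. By Chebyshev's inequality, a.a.s.\ $W\ge q^n/2$.

Taking $\omega=1$ in \eqref{eq-pair} and using Markov's inequality, a.a.s.\ $\sum_\sigma\prod_c w_c(\sigma)^2\le nq^n(1+1/b)^m$. Only viable genotypes contribute to $W$, so the Cauchy--Schwarz inequality gives $Z\ge q^ne^{-m/b}/(4n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-sub}]
Let $j=\lceil u/\ell\rceil$. If $d(\sigma,\tau)=j$, then a random incompatibility is contained in at least one of $\sigma,\tau$ with probability at least
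\begin{equation*}
q^{-k}\bigl(2-(1-j/n)^k\bigr)\ge q^{-k}\Bigl(1+\frac{kj}{n}\Bigl(1-\frac1\ell\Bigr)\Bigr).
\end{equation*}
Now $mq^{-k}=\lambda u+O(1)$ and $\lambda(1-1/\ell)\ge\ell+2\log\ell-2$. The expected number of ordered pairs of viable genotypes at distance $j$ is therefore at most
\begin{equation*}
q^n(eqk\ell)^j\exp\bigl(-\lambda u-j(\ell+2\log\ell-2)+O(1)\bigr)\le q^ne^{-\lambda u-3j}.
\end{equation*}
By Markov's inequality and Proposition~\ref{prop-Z}, a.a.s.\ at most $e^{-j}Z$ viable genotypes belong to such a pair. A component that contains some other viable genotype lies within distance $j$ of it. It then has at most $(eqk\ell)^j\le e^{2u}$ vertices, which is less than $e^{-j}Z$ because $Z\ge q^ne^{-n/16-j}$.
\end{proof}

\section{Supercritical behavior}\label{sec-super}

\begin{theorem}[\bf\ref{thm-giant} restated]
Fix $q\ge2$, let $k$ be sufficiently large, and suppose that $0<\lambda\le\log k-26\log\log k$. Then a.a.s.\ there is a set of at least $(1-e^{-n/k})Z$ viable genotypes, any two of which are joined by a path in $G$ of length at most $Cn$, where $C=C(k)$.
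\end{theorem}

From now on $ke^{-\lambda}\ge\ell^{26}$. In particular $\alpha\le q^k$, and Proposition~\ref{prop-Z} gives, a.a.s.,
\begin{equation}\label{eq-Z}
Z\ge q^ne^{-\ell u}.
\end{equation}
We use three parameters:
\begin{equation*}
g=\ell^{-2}u,\qquad L=\lceil\ell^{8}\rceil,\qquad s=\lceil\ell^{-19}u\rceil .
\end{equation*}
Note that $L^2s\le2g/\ell$. We first record some standard sparsity properties. For a set $N$ of loci, $|c\cap N|$ denotes the number of loci of $c$ that lie in $N$.

\begin{lem}\label{lem-sparse}
There is $\delta=\delta(k,q)>0$ such that the following hold a.a.s.
\begin{enumerate}
\item[(a)] No two loci occur together in three incompatibilities, and no locus occurs in more than $\log n$ incompatibilities.
\item[(b)] Any $j\le g$ incompatibilities involve at least $16j$ loci.
\item[(c)] Every set $N$ of at most $\delta n$ loci satisfies $\sum_c(|c\cap N|-1)_+\le1.1|N|$.
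\end{enumerate}
\end{lem}

\begin{proof}
The probability that (a) fails is at most $n^2m^3(k/n)^6+n(e\alpha k/\log n)^{\log n}=o(1)$. The probability that (b) fails is at most
\begin{equation*}
\sum_{1\le j\le g}\binom mj\binom n{16j}\Bigl(\frac{16j}n\Bigr)^{kj}
\le\sum_{1\le j\le g}\Bigl[16e^{17}q^k\Bigl(\frac{16j}n\Bigr)^{k-17}\Bigr]^j=o(1),
\end{equation*}
since the bracket is at most $1/2$ and tends to zero for fixed $j$. For (c), let $|N|=v\ge1$. Each incompatibility satisfies
\begin{equation*}
\E\,(n/v)^{(|c\cap N|-1)_+}\le1+\sum_{i\ge2}\binom ki\Bigl(\frac vn\Bigr)^i\Bigl(\frac nv\Bigr)^{i-1}\le1+\frac{2^kv}{n}.
\end{equation*}
By Markov's inequality and a union bound, (c) fails with probability at most
$\sum_{1\le v\le\delta n}[e^{1+(2q)^k}(v/n)^{0.1}]^v$, which is $o(1)$ for small $\delta$.
\end{proof}

Sections~\ref{sec-lower} and~\ref{sec-exact} are deterministic, and in them we assume (a) and (b).

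\subsection{Free Loci Near a Typical Genotype}\label{sec-free}

For a genotype $\sigma$, viable or not, and a set $H$ of loci, let
\begin{equation*}
S(\sigma,H)=\sigma\cup(H\times\Z_q).
\end{equation*}
These are the alleles that can appear when the loci in $H$ are allowed to mutate. For a locus $y$, let $y^+$ be the allele $(y,\sigma_y+1)$ and let $\sigma^y$ be the genotype obtained by this mutation. For a set $Y$ of loci write $Y^+=\{y^+:y\in Y\}$. The following three notions refer to the pair $(\sigma,H)$.
\begin{itemize}
\item An incompatibility is {\em active} if it is contained in $S(\sigma,H)$. Their number is $A_\sigma(H)$.
\item A locus $y$ is {\em free} if $y\notin H$ and no incompatibility $c$ satisfies $y^+\in c\subset S(\sigma,H)\cup\{y^+\}$.
\item An incompatibility is {\em stuck} if it is active and none of its loci is free.
\end{itemize}
None of these notions depends on the values of $\sigma$ on $H$. When $H$ grows, active incompatibilities stay active and stuck ones stay stuck.

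Call $\sigma$ {\em regular} if, for every $H$ with $|H|\le g$, at most $\ell^5u$ incompatibilities are active and at most $s$ are stuck. Call $\sigma$ {\em good} if $A_\sigma(H)\le\ell^2u$ whenever $|H|\le g$, and every genotype within distance $\ell^3u$ of $\sigma$ is regular.

\begin{lem}\label{lem-good}
A.a.s.\ at most $q^ne^{-\ell^2u}$ genotypes are not good.
\end{lem}

\begin{proof}
Let the number of incompatibilities be Poisson with mean $m$. Returning to exactly $m$ of them multiplies probabilities by at most $O(\sqrt n)$. For a set $S$ of alleles, the mean number of incompatibilities inside $S$ is at most
\begin{equation}\label{eq-mean}
\frac{m|S|^k}{q^k\,n(n-1)\cdots(n-k+1)}=(1+o(1))\,\lambda u\,(|S|/n)^k .
\end{equation}
In the same way, the mean number consisting of one given allele outside $S$ and $k-1$ alleles of $S$ is at most $(1+o(1))\lambda(|S|/n)^{k-1}$.

Fix $\sigma$ and $H$ with $|H|\le g$, and let $S=S(\sigma,H)$. Then $(|S|/n)^k\le e^{q/\ell^2}$. So $A_\sigma(H)$ is Poisson with mean at most $2\ell u$, and
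\begin{equation}\label{eq-active}
\Pb\bigl(A_\sigma(H)\ge tu\bigr)\le(2e\ell/t)^{tu}\le e^{-2tu}\qquad\text{for }t\ge\ell^2 .
\end{equation}

Each locus outside $H$ is free with probability at least $e^{-\lambda-1}\ge\ell^{26}/(ek)$. These events are independent of one another and of the active incompatibilities, because they concern disjoint families of possible incompatibilities. By the Chernoff bound,
\begin{equation}\label{eq-free}
\Pb\bigl(\text{fewer than $\ell^{25}u$ loci are free}\bigr)\le e^{-\ell^{25}u}.
\end{equation}
Condition on the set of free loci, and suppose that it has at least $\ell^{25}u$ elements. The stuck incompatibilities are those inside the subset of $S$ obtained by deleting the alleles at free loci. This subset has size at most $n+qg-\ell^{25}u$. By \eqref{eq-mean}, their number is Poisson with mean at most $2\ell ue^{-\ell^{25}}$, and it exceeds $s$ with probability at most
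\begin{equation*}
\bigl(2e\ell^{20}e^{-\ell^{25}}\bigr)^s\le e^{-\ell^6u/2}.
\end{equation*}

There are at most $(en/g)^g\le e^u$ choices of $H$. Hence $\sigma$ fails to be regular with probability at most $e^{-\ell^5u}$. A ball of radius $\ell^3u$ has at most $e^{2\ell^4u}$ elements. Using \eqref{eq-active} again with $t=\ell^2$, we find that $\sigma$ fails to be good with probability at most $e^{-3\ell^2u/2}$. Markov's inequality finishes the proof.
\end{proof}

\subsection{Lowering a Chain of Genotypes}\label{sec-lower}

It will not be enough to make the number $A_\sigma(\emptyset)$ of incompatibilities carried by $\sigma$ small. We must also ensure that no small set of loci activates many of them. The following integer-valued potential controls both:
\begin{equation*}
F(\sigma)=\max_{|H|\le g}\bigl(A_\sigma(H)-L|H|\bigr).
\end{equation*}

\begin{lem}\label{lem-step}
Let $\sigma_1,\sigma_2,\sigma_3$ be regular genotypes that agree outside a set $D$ of at most $g/2$ loci, and suppose that $F(\sigma_1)>s$. Then there is a locus $y\notin D$ such that
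\begin{equation*}
F(\sigma_1^y)<F(\sigma_1),\qquad F(\sigma_2^y)\le F(\sigma_2),\qquad F(\sigma_3^y)\le F(\sigma_3),
\end{equation*}
and such that $\sigma_i^y$ is viable whenever $\sigma_i$ is.
\end{lem}

\begin{proof}
Write $A_i=A_{\sigma_i}$. An incompatibility is counted by $A_i(J)$ exactly when $J$ contains all the loci at which it differs from $\sigma_i$. So $A_i$ is supermodular:
\begin{equation*}
A_i(J)+A_i(J')\le A_i(J\cup J')+A_i(J\cap J').
\end{equation*}
Let $H_i$ maximize $A_i(H)-\frac L2|H|$ over $|H|\le g$. The maximum is nonnegative, so regularity gives $|H_i|\le2\ell^5u/L\le g/6$. We claim that
\begin{equation}\label{eq-outside}
A_i(J)\le A_i(J\cap H_i)+\tfrac L2|J\setminus H_i|\qquad\text{whenever }|J|\le g .
\end{equation}
If $|J|\le g/2$, then $|J\cup H_i|\le g$, and supermodularity and the choice of $H_i$ give
\begin{equation*}
A_i(J)-A_i(J\cap H_i)\le A_i(J\cup H_i)-A_i(H_i)\le\tfrac L2|J\setminus H_i| .
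\end{equation*}
If $|J|>g/2$, then $\frac L2|J\setminus H_i|\ge Lg/6\ge\ell^5u\ge A_i(J)$. This proves \eqref{eq-outside}.

By \eqref{eq-outside}, every set that attains the maximum in $F(\sigma_1)$ is a subset of $H_1$. By supermodularity these sets are closed under intersection. Let $J_0$ be the smallest of them, and let $H=D\cup H_1\cup H_2\cup H_3$, so that $|H|\le g$. We have $A_1(J_0)\ge F(\sigma_1)>s$, while at most $s$ incompatibilities are stuck in $(\sigma_1,H)$. So some incompatibility $c$ that is active in $(\sigma_1,J_0)$ has a locus $y$ that is free in $(\sigma_1,H)$. Since $D\subset H$, this locus is free in $(\sigma_i,H)$ for all three $i$.

Let $|J|\le g$. An incompatibility that is active in $(\sigma_i^y,J)$ but not in $(\sigma_i,J)$ contains $y^+$. As $y$ is free, it must also involve a locus of $J\setminus H$ other than $y$. By Lemma~\ref{lem-sparse}(a),
\begin{equation}\label{eq-new}
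A_{\sigma_i^y}(J)\le A_i(J)+2|J\setminus H_i| .
\end{equation}
Taking $J=\emptyset$ shows that viability is preserved. Combining \eqref{eq-outside} and \eqref{eq-new},
\begin{equation*}
A_{\sigma_i^y}(J)-L|J|\le A_i(J\cap H_i)-L|J\cap H_i|-\bigl(\tfrac L2-2\bigr)|J\setminus H_i|\le F(\sigma_i).
\end{equation*}
Suppose that equality holds throughout for $i=1$. Then $J\subset H_1$ and $J$ attains the maximum in $F(\sigma_1)$, so $J_0\subset J$ and $y\notin J$. But then $c$ is active in $(\sigma_1,J)$ and not in $(\sigma_1^y,J)$, which makes \eqref{eq-new} strict. Hence $F(\sigma_1^y)<F(\sigma_1)$.
\end{proof}

\begin{lem}\label{lem-batch}
Let $\sigma_1,\sigma_2,\sigma_3$ agree outside a set of at most $6s$ loci, and suppose that every genotype within distance $3s$ of one of them is regular. If $F(\sigma_i)\le f$ for each $i$, then there is $z\in\Z_q^n$ with at most $3s$ nonzero coordinates such that
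\begin{equation*}
F(\sigma_i+z)\le\max(f-s,s)\qquad\text{for each }i .
\end{equation*}
If $\sigma_i$ is viable, it is joined to $\sigma_i+z$ by a path in $G$ of length at most $3s$.
\end{lem}

\begin{proof}
While one of the three potentials exceeds $\max(f-s,s)$, apply Lemma~\ref{lem-step} with that genotype in first place, and make the resulting mutation in all three. No potential ever increases, so each genotype takes first place at most $s$ times.
\end{proof}

A {\em chain} of length $r\ge1$ is a sequence of genotypes $\rho_0,\dots,\rho_r$ with $d(\rho_{i-1},\rho_i)\le3s$ for all $i$. Its {\em height} is $\max_iF(\rho_i)$.

\begin{prop}\label{prop-lower}
Suppose that viable genotypes $\sigma$ and $\tau$ are the ends of a chain of good genotypes of length $r$. Let $t=\lceil\ell^2u/s\rceil$. Then there is a chain of regular genotypes, of height at most $s$ and length at most $5^tr$, whose ends are viable and are joined to $\sigma$ and $\tau$ by paths in $G$ of length at most $3st$.
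\end{prop}

\begin{proof}
The given chain has height at most $\ell^2u\le st$. We describe an operation that turns a chain $\rho_0,\dots,\rho_r$ of height at most $f$, where $f\ge s$, into one of height at most $f'=\max(f-s,s)$.

For $1\le i\le r$, apply Lemma~\ref{lem-batch} to $\rho_{i-1},\rho_i,\rho_i$ to obtain $z_i$. Both $\rho_{i-1}+z_i$ and $\rho_i+z_i$ have potential at most $f'$, and they are within distance $3s$ of each other. It remains to link $\rho_i+z_i$ with $\rho_i+z_{i+1}$ for $1\le i<r$. Apply Lemma~\ref{lem-batch} to these two genotypes and $\rho_i$ to obtain $z_i'$. Then
\begin{equation*}
\rho_i+z_i,\quad \rho_i+z_i+z_i',\quad \rho_i+z_i',\quad \rho_i+z_{i+1}+z_i',\quad \rho_i+z_{i+1}
\end{equation*}
is a chain of height at most $f'$. Together these pieces form a chain from $\rho_0+z_1$ to $\rho_r+z_r$ of length at most $5r$. If the old ends are viable, each is joined to the corresponding new end by a path in $G$ of length at most $3s$.

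We perform the operation $t$ times. Every genotype whose regularity is needed in one operation, and every genotype produced by it, is within distance $6s$ of the current chain. So all of them are within distance $6st\le\ell^3u$ of a good genotype, and are regular.
\end{proof}

\subsection{From a Low Chain to a Viable Path}\label{sec-exact}

An {\em allocation} for a family of incompatibilities assigns to each member two of its loci, which it {\em owns}, so that no locus is owned twice. Allocations produce paths in $G$ as follows.

\begin{lem}\label{lem-settle}
Let $S$ be a set of alleles, and fix an allocation for the family of all incompatibilities contained in $S$. Let $\sigma^*\subset S$ be a genotype whose allele at each owned locus differs from that of the owner. Then $\sigma^*$ is viable, and every viable $\tau\subset S$ is joined to $\sigma^*$ by a path in $G$ of length $d(\tau,\sigma^*)$.
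\end{lem}

\begin{proof}
Only incompatibilities contained in $S$ matter. Call one of them {\em settled} if the current genotype $\tau$ agrees with $\sigma^*$ at one of the loci that it owns. A settled incompatibility is not contained in $\tau$, and it stays settled as further loci are changed to their values in $\sigma^*$. In particular $\sigma^*$ is viable.

Suppose that $j\ge1$ incompatibilities are unsettled. For each of them mark one locus at which it differs from $\tau$. They own $2j$ loci, so one of these is unmarked. Change it to its value in $\sigma^*$. The genotype remains viable and one more incompatibility is settled. Once all are settled, change the remaining loci in any order.
\end{proof}

The next lemma says that an allocation can be found without activating anything new, unless some incompatibilities can be made stuck with few additional loci. Its proof follows Haxell's method~\cite{Hax}.

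\begin{lem}\label{lem-tree}
Let $\cT$ be a family of incompatibilities that are active in $(\sigma,H)$, and let $S=S(\sigma,H)$. At least one of the following holds.
\begin{enumerate}
\item[(i)] There is an allocation for $\cT$ whose set $Y$ of owned loci is disjoint from $H$, such that every incompatibility contained in $S\cup Y^+$ is contained in $S$.
\item[(ii)] There are a nonempty family $\cF\subset\cT$ and a set $N$ of at most $4|\cF|$ loci such that every member of $\cF$ is stuck in $(\sigma,H\cup N)$.
\end{enumerate}
\end{lem}

\begin{proof}
Give each member of $\cT$ two {\em slots}. A {\em filling} places distinct loci outside $H$ in some of the slots, each slot receiving a locus of its own incompatibility. We require of the set $M$ of placed loci that every incompatibility contained in $S\cup M^+$ is contained in $S$. Suppose that (i) fails. Fix a largest set of slots that can be filled, and a slot $t_0$ outside it. We consider only fillings of this set of slots.

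Given a filling, a {\em search} is a sequence of loci $x_1,\dots,x_j$, with $j\ge0$, constructed as follows. Start with $N_0=\emptyset$ and $T_0=\{t_0\}$. At stage $i$:
\begin{enumerate}
\item Choose a locus $x_i$ that is free in $(\sigma,H\cup N_{i-1})$ and belongs to an incompatibility with a slot in $T_{i-1}$.
\item Let $Y_i$ consist of those $w\in M\setminus N_{i-1}$ for which either $w=x_i$, or some incompatibility inside $S\cup(M\cup\{x_1,\dots,x_i\})^+$ contains both $w^+$ and $x_i^+$.
\item Let $N_i=N_{i-1}\cup\{x_i\}\cup Y_i$, and obtain $T_i$ from $T_{i-1}$ by adding the slots that hold $Y_i$.
\end{enumerate}
We require $Y_1,\dots,Y_{j-1}$ to be nonempty. Choose the filling and the search so that $(|Y_1|,\dots,|Y_j|,\infty)$ is lexicographically least.

Suppose first that no $Y_i$ is empty. The search cannot be extended, since an extension would be lexicographically smaller. So the family $\cF$ of incompatibilities with a slot in $T_j$ is stuck in $(\sigma,H\cup N_j)$. The sets $Y_i$ are disjoint, so
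\begin{equation*}
|N_j|\le2\sum_i|Y_i|\le2|T_j|\le4|\cF|,
\end{equation*}
and (ii) holds.

It remains to rule out $Y_j=\emptyset$. In that case $x_j\notin M$. Moreover, no incompatibility inside $S\cup(M\cup\{x_1,\dots,x_j\})^+$ contains $x_j^+$. For such an incompatibility would lie in $S\cup N_{j-1}^+\cup\{x_j^+\}$, and $x_j$ is free in $(\sigma,H\cup N_{j-1})$. So we obtain a filling by placing $x_j$ in a slot $t\in T_{j-1}$ of its incompatibility, discarding the previous occupant. By maximality $t\ne t_0$. Hence $t$ held some $w\in Y_i$ with $i<j$.

Run $x_1,\dots,x_i$ with the new filling. The locus $x_j$ contributes no incompatibility at step~2. For $h<i$, none of the incompatibilities found at stage $h$ contained $w^+$, because $w\notin N_h$. So the first $i-1$ stages are unchanged, $x_i$ is still a permitted choice, and the new $Y_i$ is contained in the old $Y_i\setminus\{w\}$. This contradicts minimality.
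\end{proof}

\begin{prop}\label{prop-local}
Let $\sigma$ be regular with $F(\sigma)\le s$.
\begin{enumerate}
\item[(a)] There is a viable genotype within distance $13Ls$ of $\sigma$.
\item[(b)] If $|D|\le30Ls$, then any two viable genotypes that agree with $\sigma$ outside $D$ are joined by a path in $G$ of length at most $2n$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $D$ with $|D|\le30Ls$. Consider pairs $(\cE,H)$ in which $\cE$ is a family of incompatibilities, $H\supset D$ is a set of loci, and
\begin{itemize}
\item $|H|\le\min(g,\,|D|+6|\cE|)$;
\item every member of $\cE$ is stuck in $(\sigma,H)$;
\item $\cE$ has an allocation with all owned loci in $H$.
\end{itemize}
The pair $(\emptyset,D)$ qualifies. Choose a pair with $|\cE|$ as large as possible. Regularity gives $|\cE|\le s$. Hence $|H|\le|D|+6s\le31Ls$, and the bound on $F(\sigma)$ gives
\begin{equation}\label{eq-few}
A_\sigma(H)\le L|H|+s\le32L^2s .
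\end{equation}
Apply Lemma~\ref{lem-tree} to the family $\cT$ of active incompatibilities not in $\cE$.

Suppose that (ii) holds. Since $|\cE\cup\cF|\le g$, Lemma~\ref{lem-sparse}(b) and Hall's theorem show that $\cE\cup\cF$ has an allocation. Starting from the allocation for $\cE$ and augmenting along alternating paths, we obtain one that uses only $2|\cF|$ loci not already owned. Add these loci and $N$ to $H$, and call the result $H'$. Then
\begin{equation*}
|H'|\le|H|+6|\cF|\le31Ls+192L^2s\le g .
\end{equation*}
So $(\cE\cup\cF,H')$ qualifies, contrary to the choice of $\cE$.

Therefore (i) holds. Let $S=S(\sigma,H)\cup Y^+$. The incompatibilities contained in $S$ are exactly those of $\cE\cup\cT$, and the allocations for $\cE$ and $\cT$ use disjoint sets of loci. The set $S$ has at least two alleles at every owned locus. So there is a genotype $\sigma^*$ as in Lemma~\ref{lem-settle} that agrees with $\sigma$ outside $H\cup Y$. Every viable genotype that agrees with $\sigma$ outside $D$ lies in $S$ and is joined to $\sigma^*$, which proves (b). For (a), take $D=\emptyset$. By \eqref{eq-few},
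\begin{equation*}
d(\sigma,\sigma^*)\le|H|+2A_\sigma(H)\le6s+2(6Ls+s)\le13Ls. \qedhere
\end{equation*}
\end{proof}

\subsection{The Size of the Giant Component}\label{sec-size}

\begin{proof}[Proof of Theorem~\ref{thm-giant}]
Assume \eqref{eq-Z} and the conclusions of Lemmas~\ref{lem-sparse} and~\ref{lem-good}. Call an ordered pair $(\sigma,\tau)$ of genotypes good if all the genotypes
\begin{equation*}
(\tau_1,\dots,\tau_j,\sigma_{j+1},\dots,\sigma_n),\qquad 0\le j\le n,
\end{equation*}
are good. For a uniformly random pair in $\Z_q^n\times\Z_q^n$, each of these genotypes is uniform. So the number of pairs that are not good is at most
\begin{equation}\label{eq-pairs}
(n+1)q^{2n}e^{-\ell^2u}\le(n+1)e^{-\ell^2u+2\ell u}Z^2\le e^{-u}Z^2 .
\end{equation}

Let $(\sigma,\tau)$ be a good pair of viable genotypes. They are the ends of a chain of good genotypes of length $\lceil n/(3s)\rceil$. Proposition~\ref{prop-lower} gives a chain $\rho_0,\dots,\rho_r$ of regular genotypes, of height at most $s$, whose ends are joined in $G$ to $\sigma$ and $\tau$ by paths of length at most $n$. Since $n/s\le k\ell^{19}$, the length $r$ is bounded in terms of $k$.

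By Proposition~\ref{prop-local}(a) we can choose a viable $\pi_i$ within distance $13Ls$ of each $\rho_i$, with $\pi_0=\rho_0$ and $\pi_r=\rho_r$. Both $\pi_i$ and $\pi_{i+1}$ agree with $\rho_i$ outside a set of at most $26Ls+3s\le30Ls$ loci. By Proposition~\ref{prop-local}(b) they are joined in $G$ by a path of length at most $2n$. So $\sigma$ and $\tau$ are joined by a path of length at most $(2r+2)n$.

By \eqref{eq-pairs}, some viable $\sigma$ forms a good pair with at least $(1-e^{-u})Z$ viable genotypes. Any two of these are joined through $\sigma$, which proves the theorem.
\end{proof}

\section{Compensating a Single Mutation}\label{sec-loose}

\begin{theorem}[\bf\ref{thm-loose} restated]
Under the hypotheses of Theorem~\ref{thm-giant}, a.a.s.\ at least $(1-e^{-n/k})Z$ viable genotypes $\sigma$ have the following property. For every allele $(x,a)$ there is a path in $G$ of length at most $n^{1-1/(5\log\log n)}$ from $\sigma$ to a genotype containing $(x,a)$.
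\end{theorem}

In this section, free means free in $(\sigma,\emptyset)$. An incompatibility $c$ is a {\em blocker} of the locus $y$ if $c\setminus\sigma=\{y^+\}$. Thus the free loci are those with no blocker. A blocker is {\em poor} if fewer than $8$ of its loci are free.

\begin{lem}\label{lem-poor}
A.a.s.\ at most $e^{-u}Z$ genotypes have more than $g/2$ poor blockers.
\end{lem}

\begin{proof}
Fix $\sigma$, use the Poisson model from the proof of Lemma~\ref{lem-good}, and condition on the number of blockers of each locus. The total number of blockers is Poisson with mean at most $\ell n$. Together with \eqref{eq-free}, this shows that, except with probability $2e^{-\ell^{25}u}$, there are at most $kn$ blockers and at least $\ell^{25}u$ free loci.

The other $k-1$ loci of a blocker of $y$ form a uniform subset of $[n]\setminus\{y\}$, independently for different blockers. The number of free loci among them is hypergeometric with mean at least $\ell^{25}/2$. So each blocker is poor with probability at most $e^{-\ell^{24}}$, and more than $g/2$ are poor with probability at most
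\begin{equation*}
\bigl(2ek^2\ell^2e^{-\ell^{24}}\bigr)^{g/2}\le e^{-\ell^{21}u}.
\end{equation*}
The lemma follows from Markov's inequality and \eqref{eq-Z}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-loose}]
Assume the conclusions of Lemma~\ref{lem-sparse}. Let $\sigma$ be viable with at most $g/2$ poor blockers, and let $a\ne\sigma_x$. For the one locus $x$, redefine $x^+$ to be $(x,a)$, redefine its blockers accordingly, and declare all of them poor. There are now at most $g/2+\log n\le g$ poor blockers. By Lemma~\ref{lem-sparse}(b) and Hall's theorem, we can reserve $16$ loci in each of them, with no locus reserved twice.

We first find a small set of loci within which the compensation will take place. Give every blocker a {\em list} of $8$ of its loci. For a poor blocker, choose the list uniformly from its reserved loci, independently of the others. For any other blocker, choose $8$ free loci. Let $N$ be the smallest set that contains $x$ and contains the list of every blocker of each of its elements.

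If $y$ is reserved by a blocker of $y'$, call $y'$ the parent of $y$. Each locus has at most one parent. Say that $y$ has depth $j$ if its sequence of successive parents first reaches $x$ after $j$ steps. A locus can be reached from $x$ through the lists of poor blockers only if it has finite depth. If its depth is $j$, this happens with probability $2^{-j}$, since it requires the right choice in $j$ distinct lists. At most $(16\log n)^j$ loci have depth $j$. Splitting at depth $j_0=\lfloor\log n/(3\log\log n)\rfloor$, the expected number of loci so reached is at most $\sqrt n+n2^{-j_0}$. The loci in all other lists are free, so apart from $x$ they have no blockers. We can therefore fix the lists so that
\begin{equation}\label{eq-N}
|N|\le(1+8\log n)\bigl(\sqrt n+n2^{-j_0}\bigr)\le n^{1-1/(5\log\log n)} .
\end{equation}

Next we construct an allocation for the blockers of the loci in $N$. Consider any $j\ge1$ of these blockers, and let $N'\subset N$ consist of $x$ and their lists. Call a locus $y\ne x$ {\em private} if it lies in exactly one of the $j$ lists, and no incompatibility $c$ with $|c\setminus\sigma|\ge2$ involves both $y$ and another locus of $N'$. We claim that one of the lists has two private loci.

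Suppose not, and let $v\le8j$ be the number of loci in exactly one list. Then $|N'|\le v+(8j-v)/2+1$. In the sum $\sum_c(|c\cap N'|-1)_+$, the $j$ blockers contribute at least $7j$. At least $v-j-1$ loci lie in incompatibilities that are not blockers and have two or more loci in $N'$, and these incompatibilities contribute at least $(v-j-1)/2$. By \eqref{eq-N} we may apply Lemma~\ref{lem-sparse}(c), which gives
\begin{equation*}
7j+\tfrac12(v-j-1)\le1.1\bigl(\tfrac12v+4j+1\bigr).
\end{equation*}
This says that $2.1j\le0.05v+1.6\le0.4j+1.6$, which is false for $j\ge1$. The claim follows.

Now start with all blockers of the loci in $N$. Repeatedly take one whose list has two loci that are private with respect to the remaining family, let it own them, and remove it from the family. No locus is owned twice, and $x$ is not owned. Let $U\subset N$ consist of $x$ and the owned loci, and let $S=\sigma\cup U^+$.

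Let $c\subset S$ be an incompatibility. As $\sigma$ is viable, $c\setminus\sigma$ is nonempty. If it had two or more alleles, consider the first of their loci to become owned. At that moment the others were in $N'$, so this locus was not private. Hence $c$ is a blocker of a locus in $U$, and it owns two loci. The set $S$ has two alleles at every locus of $U$, and $x$ is not owned, so we can choose the genotype $\sigma^*$ of Lemma~\ref{lem-settle} to contain $(x,a)$. That lemma joins $\sigma$ to $\sigma^*$ by a path in $G$ of length at most $|N|$. The theorem follows from \eqref{eq-N} and Lemma~\ref{lem-poor}.
\end{proof}

\end{document}
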